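# Surface transition in the collapsed phase of a non-directed ring polymer along a hard wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a self-avoiding polygon of length $n$ in the upper half of the square lattice, with a reward $\beta$ for each self-touching and a reward $\delta$ for each contact with the horizontal axis. No directedness and no restriction on the shape is imposed. Physicists have predicted that, at low temperature, a *surface-attached globule* phase lies between the desorbed globule and the adsorbed phase. We prove this for all large $\beta$. The free energy does not depend on $\delta$ up to a critical value $\delta_c(\beta)$, but its correction of order $\sqrt n$ has a singularity strictly between $0$ and $\delta_c(\beta)$. The number of contacts is at most logarithmic for small $\delta>0$, of order $\sqrt n$ on an interval below $\delta_c(\beta)$, and of order $n$ above $\delta_c(\beta)$.

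## Notation

Let $\mathbb H=\mathbb Z\times\{0,1,2,\dots\}$, and call its lowest row the *wall*. Connectivity refers to nearest neighbours and distances to the sup norm. For $B\subset\mathbb Z^2$, $\partial B$ is the set of edges with exactly one endpoint in $B$, and $B^{[t]}$ is the set of sites of $\mathbb H$ within distance $t$ of $B$. Lengths of polygons are even.

## 1. Introduction

A polymer in a poor solvent folds into a globule. Next to an attractive wall, three regimes are expected at low temperature. A weak attraction leaves the globule essentially free, and a strong one spreads it into a layer. In between, it should sit on the wall like a drop.

This last phase was proposed by Singh, Giri and Kumar [15] from enumerations on the square lattice, and was studied further in [11, 14]. The transition leading to it does not show in the free energy, which makes it hard to locate. Owczarek, Rechnitzer, Krawczyk and Prellberg [12] suggested, from simulations in three dimensions, that it might occur at zero wall attraction.

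The rigorous results concern directed models. Legrand and Pétrélis [9] proved the surface transition for a partially directed walk restricted to a single bead. Angot, Pétrélis and Poisat [1] treated a partially directed walk attracted by a vertical wall. Both works rest on a random walk representation that requires directedness.

Without directedness, the free energy is known to exist for interacting polygons [16, 17] and for weakly attracting spread-out walks [7]. A collapse transition is known for prudent walks [13]. We refer to [2] for a review. We know of no published proof of a collapsed phase for the unrestricted model, so the estimates we need on that phase are proved here.

The aim of this paper is to establish the surface transition for all self-avoiding polygons of the square lattice. Section 2 defines the model and describes its bulk phase diagram (Theorem 2.1). Section 3 states the main result, Theorem 3.1, which is proved in Section 4. Theorem 2.1 is proved in Section 5, and the technical results in Section 6.

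## 2. Description of the model and phase diagram

### 2.1. The model

A *polygon* is a cycle of $\mathbb Z^2$. Let $\Omega_n^+$ be the set of polygons in $\mathbb H$ that have $n$ sites and touch the wall, up to horizontal translation. For a polygon $\omega$, let $A_\omega$ be its set of sites and $Q(\omega)$ the number of them on the wall. A *self-touching* is a pair of neighbouring sites of $\omega$ that are not consecutive. For $\beta,\delta\ge0$ we set

$$H(\omega)=\beta\,\#\{\text{self-touchings}\}+\delta Q(\omega)=\beta n-\tfrac\beta2|\partial A_\omega|+\delta Q(\omega),$$

$$Z_{n,\beta,\delta}=\sum_{\omega\in\Omega_n^+}e^{H(\omega)},\qquad \mathbf P_n^{\beta,\delta}(\omega)=\frac{e^{H(\omega)}}{Z_{n,\beta,\delta}}.$$

At $\delta=0$ this is the model without a wall, up to translation.

The *outer boundary* $\Gamma(\omega)$ is the set of edges joining $A_\omega$ to the unbounded component of its complement. Its cardinality is at least $4\sqrt n$, at least $Q(\omega)$, and at least the diameter of $\omega$.

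### 2.2. Phase diagram

**Theorem 2.1.** There are $\beta_0,c,C>0$ such that the following holds for $\beta\ge\beta_0$. The limit $f(\beta,\delta)=\lim_n\frac1n\log Z_{n,\beta,\delta}$ exists. There is $\delta_c=\delta_c(\beta)\in[c\beta,\beta+8]$ such that $f(\beta,\delta)=f(\beta,0)$ if and only if $\delta\le\delta_c$. Moreover, with positive constants $c',C'$ depending on $(\beta,\delta)$:

(i) if $\delta<\delta_c$, then $\mathbf P_n^{\beta,\delta}(|\Gamma|\le C'\sqrt n)\to1$, and for large $n$,
$$e^{nf(\beta,0)-C\beta\sqrt n}\le Z_{n,\beta,\delta}\le e^{nf(\beta,0)-c'\sqrt n};$$

(ii) if $\delta>\delta_c$, then $\mathbf P_n^{\beta,\delta}(Q\ge c'n)\to1$.

Thus $\{\delta<\delta_c\}$ is a collapsed phase, in which the polymer has diameter of order $\sqrt n$.

## 3. Inside the collapsed phase: the surface transition

**Theorem 3.1.** There are $\beta_0,c>0$ such that, for $\beta\ge\beta_0$, there are $c',C'>0$ with the following properties for all large $n$.

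(i) If $0\le\delta\le ce^{-\beta}$, then $Z_{n,\beta,0}\le Z_{n,\beta,\delta}\le n^{C'}Z_{n,\beta,0}$.

(ii) If $\delta\ge\delta_c(\beta)-c\beta$, then $Z_{n,\beta,\delta}\ge e^{c'\sqrt n}Z_{n,\beta,0}$.

Let $\Delta_n(\delta)=n^{-1/2}\log(Z_{n,\beta,\delta}/Z_{n,\beta,0})$, and set

$$\underline\delta_s=\sup\{\delta:\limsup_n\Delta_n(\delta)=0\},\qquad\overline\delta_s=\sup\{\delta:\liminf_n\Delta_n(\delta)=0\}.$$

The theorem gives
$$0<ce^{-\beta}\le\underline\delta_s\le\overline\delta_s\le\delta_c-c\beta .$$

Define the surface free energy by
$$\Phi(\beta,\delta)=\limsup_n n^{-1/2}\big(\log Z_{n,\beta,\delta}-nf(\beta,0)\big).$$

**Corollary 3.2.** Let $\beta\ge\beta_0$.

(i) There is $\delta_s\in[\underline\delta_s,\overline\delta_s]$ such that $\Phi(\beta,\cdot)$ is constant on $[0,\delta_s]$ and strictly increasing on $[\delta_s,\delta_c)$. In particular it is not analytic at $\delta_s$.

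(ii) If $\delta<\underline\delta_s$, then $Q/\sqrt n\to0$ in probability. If $\delta\le ce^{-\beta}$, then $Q=O(\log n)$ with probability tending to one.

(iii) If $\overline\delta_s<\delta<\delta_c$, then $\mathbf P_n^{\beta,\delta}(c'\sqrt n\le Q\le C'\sqrt n)\to1$ for some $c',C'>0$.

Item (iii) is the surface-attached globule. The bound $\underline\delta_s>0$ excludes, for the present model, the alternative raised in [12].

### 3.1. Discussion

The interior of a directed globule is frozen. Here it resembles a Hamiltonian cycle with a few holes and has positive entropy. We have no mixing estimate for it, and we do not know that its equilibrium state is unique. The proof uses three ideas that need neither.

First, we fill empty regions with a sample of an optimal dense state, in the spirit of Zahradník's form of Pirogov–Sinai theory [18]. Entropy inequalities replace the cluster expansion.

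Second, the lattice is bipartite, so a dense configuration carries a conserved flux. This is the gradient of a height function familiar from compact polymers [8]. Gluing two configurations with different fluxes creates holes. We show that these cost strictly less than $\beta/2$ per unit length, which is what the removal of a surface gains.

Third, the resulting constants are far from sharp, so we cannot compare surface tensions as in [14]. Instead we observe that near $\delta_c$ an adsorbed film costs almost nothing, and that covering it with dense material is a gain. We cut a free globule in two and lay each half on such a film.

Merging cycles by local flips is a standard device (see e.g. [3]). Joining polygons by sliding follows Madras [10]. Step 5 adapts an argument of Hammersley, Torrie and Whittington [6].

### 3.2. Open problems

The following are not proved here.

1. That the limit defining $\Phi$ exists, and that $\underline\delta_s=\overline\delta_s$.
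2. The same results for open walks. Our bounds on the cost of moving an endpoint have the same order $\sqrt n$ as the effect to be detected.
3. The same results on $\mathbb Z^3$, or for all $\beta$ above the collapse point.

## 4. Proof of Theorem 3.1

Steps 1 to 4 concern the collapsed phase, and Section 5 uses only these steps. Step 5 proves (i). Steps 6 to 8, which also use Section 5, prove (ii).

Set $b=\beta/2$. The constants $s,\alpha_0,\alpha,\kappa,r_0$ below are absolute. We choose, in this order, $\varepsilon>0$ small, $\varepsilon_0>0$ small, an integer $k$ large, and $\beta$ large. Constants $C,c$ may depend on $\varepsilon$, but not on $\varepsilon_0,k,\beta$. We write $\iota$ for any quantity that can be made arbitrarily small by taking $k$ large and then $\beta$ large. In $O(\cdot)$ and $o(\cdot)$, $\beta$ is fixed.

We use three standard facts on the Shannon entropy $\mathsf H$ and the specific entropy $h$ (see [5, Ch. 15]).

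- **(E1)** For positive weights $a$ on a finite set and a random element $X$ of it, $\log\sum a\ge\mathsf H(X)+\mathbf E\log a(X)$. Equality holds if the law of $X$ is proportional to $a$.
- **(E2)** On translation-invariant laws, $h$ is affine and upper semicontinuous. The restriction to any finite set $B$ has entropy at least $h|B|$.
- **(E3)** If $\nu_N$ are laws on $N\times N$ squares whose spatial averages converge to $\nu$, then $h(\nu)\ge\limsup\mathsf H(\nu_N)/N^2$.

### 4.1. Step 1: the dense phase

A *pattern* on $B\subset\mathbb Z^2$ is a set $\xi$ of edges meeting $B$ in which every site of $B$ has degree $0$ (vacant) or $2$ (occupied). A site thus has seven possible states. We write $A_\xi$ for the set of occupied sites. The pattern is *full* if $A_\xi=B$, and *acyclic* if it has no finite cycle. A *configuration* is a pattern on $\mathbb Z^2$.

Let $F_k$ be the number of full acyclic patterns on a $k\times k$ square, and let $s=\limsup k^{-2}\log F_k$. We have $s>0$. Indeed, cover each band of three rows by two left-to-right paths, letting the row without a horizontal edge move by one at each column. This gives $s\ge\frac16\log2$.

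For $\lambda\in\mathbb R$ and a translation-invariant law $\nu$ on acyclic configurations, put

$$u_x(\sigma)=\mathbf 1_{\{x\in A_\sigma\}}\big(\lambda+b\,\#\{y\sim x:y\notin A_\sigma\}\big),\qquad\mathcal P(\nu)=h(\nu)-\nu(u_0).$$

Let $\mathcal D$ be the compact set of such laws with $\nu(0\text{ vacant})\le\varepsilon_0$. By (E2), we may fix $\lambda$ so that

$$\max_{\mathcal D}\mathcal P=0.\tag{4.1}$$

We also fix a maximizer $\mu$ that is invariant under all lattice symmetries. By (E3), $\mathcal D$ contains a law with no vacant site and entropy at least $s$. Hence $s\le\lambda\le4$.

For a finite configuration $\sigma$ let

$$w_\delta(\sigma)=e^{-\lambda|A_\sigma|-b|\partial A_\sigma|+\delta Q(\sigma)},\qquad w=w_0,\qquad\tilde Z_n(\delta)=w_\delta(\Omega^+_n)=e^{-(\beta+\lambda)n}Z_{n,\beta,\delta}.$$

The weight of a family is the sum of the weights of its members. If $\delta\le3b$, changing $j$ sites changes $\log w_\delta$ by at most $Cbj$.

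Partition $\mathbb Z^2$ into $k\times k$ *blocks*. Two parallel edges of a unit square *agree* if both are present or both are absent. A block is

- *frozen* if it is full and, in one of the two directions, fewer than $\alpha_0k^2$ pairs of its edges agree;
- *mixed* if it is neither full nor empty;
- *bad* if it is frozen or contains an occupied site with a vacant neighbour.

Let $\chi=\frac s4k^2$ for a frozen block, $\chi=-4k^2$ for a mixed block, and $\chi=0$ otherwise.

Set $K=\kappa k$. A *window* is a set of $K$ parallel edges lying side by side. An edge whose left or lower endpoint is $(x,y)$ has sign $(-1)^{x+y}$. The *charge* $q$ of a window is the sum of the signs of its present edges, so $|q|\le K/2$. The window is *calm* if $|q|\le(1-\alpha)K/2$.

**Lemma 4.1.** There are $\alpha_0,\alpha\in(0,1)$, an even $\kappa$, and $\epsilon_k\to0$ independent of $\beta$, such that for large $k$:

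(i) $\sum_\xi e^{-\lambda|A_\xi|+\chi(\xi)}\le e^{\epsilon_kk^2}$, the sum being over acyclic patterns on a block;

(ii) a window with no bad block within distance $K$ is calm.

The proof is in Section 6.3. Suppose that $\mathcal P(\nu)\ge0$, and let $\phi$ be the number of edges of $\partial A$ per site under $\nu$. By (i), (E1) and (E2), we have $(b-4k^2)\phi+\frac s4\nu(\text{frozen})\le\epsilon_k$. Hence

$$b\phi+\nu(\text{a given block is bad})\le\iota.\tag{4.2}$$

### 4.2. Step 2: sewing two configurations

Cut the plane by horizontal and vertical lines with spacings in $[r_0,2r_0]$, and call the resulting rectangles *tiles*.

**Lemma 4.2.** For a suitable $r_0$ the following hold.

(i) Let $\mathcal T$ be a finite union of tiles. Let $\xi$ be a finite pattern on $\mathcal T^c$ that enters each component of $\mathcal T$ an even number of times. Then $\xi$ extends to a configuration in which each component of $\mathcal T$ is visited by exactly one cycle, if we disregard the corner sites that $\xi$ enters twice.

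(ii) Let $\sigma$ be a finite configuration in $\mathbb H$. Let $\mathcal N\subset\mathbb H$ be a finite set that has $v$ vacant sites and meets $j$ cycles. One can change $\sigma$ at no more than $C(v+j)$ sites of $\mathcal N^{[C]}$ so that the number of cycles is at most the number of components of the graph $\mathcal N\cup\sigma$. Here $\mathcal N$ carries its lattice edges.

Let $T=T(K)\ge\max(3K,r_0)$ be given by Lemma 6.2 below, and put

$$L=2\lceil15b/(s\varepsilon)\rceil,\qquad\rho=\lceil6/\varepsilon\rceil L,\qquad R=\rho/\varepsilon^2.$$

A *grid* is a partition of $\mathbb Z^2$ into the $L\times L$ squares of a translated lattice. Its *cells* are the intersections of these squares with $\mathbb H$. We use only grids whose cells have height at least $10T$.

Let $W$ be a union of cells. Its *collar* is the set of its sites within distance $T$ of $W^c$, and $W^\circ$ is the rest of $W$. The collar consists of $T\times T$ squares at corners of cells and of rectangles of width $T$ along sides of cells. We cut each such rectangle into a *strip*, whose length is a multiple of $K$, and one piece of length in $[T,2T]$. The pieces other than strips are called *joints*. The edges entering a strip through its long sides form pairs of facing windows, one in $\partial W$ and one in $\partial W^\circ$.

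For a pattern $\xi$ on $W^c$, let

$$\psi(\xi)=-\lambda|A_\xi|-b|\partial(A_\xi\cup W)|+\delta Q(A_\xi\cup W),$$
$$\theta(\xi)=(1-\alpha)|\partial W|+K\,\#\{\text{windows of strips in }\partial W\text{ that are not calm}\}.$$

**Proposition 4.3.** Let $W$ be finite and $\delta\le3b$. Let $\xi$ be the restriction to $W^c$ of a finite configuration in $\mathbb H$, and let $\eta$ be a configuration. Assume that $\xi$ and $\eta_{W^\circ}$ are acyclic.

Let $\mathcal Z\subset W$ be a union of cells containing the collar. Let $\mathcal N$ be the union of the joints and of the outermost rings of sites of the cells of $\mathcal Z$. Then there is a configuration $\sigma$ in $\mathbb H$ with the following properties.

(a) Outside $\mathcal N^{[C]}$, it equals $\xi$ on $W^c$ and $\eta$ on $W^\circ$.

(b) Its number of cycles is at most the number of components of $\mathcal N\cup\xi$.

(c) We have
$$\log w_\delta(\sigma)\ge\psi(\xi)-\sum_{x\in W^\circ}u_x(\eta)-2b\sum|q-q'|-Cb\,v(\eta)-\iota b|\partial W|.$$
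The second sum runs over facing windows, with $q$ the charge of $\xi$ and $q'$ that of $\eta$. The quantity $v(\eta)$ counts the $\eta$-vacant sites of $W^\circ$ that lie in $\mathcal N$ or next to the collar.

The proofs are in Sections 6.1 and 6.2. The construction and the count in (c) are local. They apply equally to a part of the collar, the rest being left empty, if no edge enters the rest and each component of that part is entered an even number of times.

### 4.3. Step 3: a Peierls estimate

In this step, $V\subset\mathbb H$ is a finite set whose components $V_i$ have connected complements and satisfy $|\partial V_i|\ge R$. Each $\partial V_i$ is then a dual cycle. So there are at most $C^r$ possible $V_i$ with perimeter $r$ and a given boundary edge.

Let $\mathcal A$ be a finite family of polygons in $\mathbb H$ that avoid $V$ and have more than $k^2$ sites. Assume that, for each of them, at most $e_0$ edges of $\partial V$ have two vacant endpoints.

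**Lemma 4.4.** Let $\delta\ge0$. There are a grid and a union of cells $W$ such that $V^{[1]}\subset W\subset V^{[2\rho]}$, every component of $W$ meets $V$, $|\partial W|\le2|\partial V|$, and

$$\sum_\xi e^{\psi(\xi)-b\theta(\xi)}\ge e^{\frac78\alpha b|\partial V|-2be_0}\,w_\delta(\mathcal A).$$

The sum is over the restrictions to $W^c$ of the polygons of $\mathcal A$.

The proof is in Section 6.4. With this $W$, we let $\mathcal Z$ be the union of the cells of $W$ within distance $2\rho$ of $\partial V$. It contains the collar and $W\setminus V$. Each of its components contains all the cells along some $\partial V_i$. Also $|\mathcal N|\le C|\partial V|$.

Put $\tau=\alpha b/4$.

**Proposition 4.5.** Assume also that every polygon of $\mathcal A$ is adjacent to every $V_i$. Let $\mathcal B$ be the set of polygons in $\mathbb H$ that coincide with a member of $\mathcal A$ outside $V^{[3\rho]}$. Then

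$$w(\mathcal A)\le e^{-3\tau|\partial V|+2be_0}\,w(\mathcal B).$$

*Proof.* Take $\delta=0$. Sample $\xi$ with law proportional to $e^{\psi-b\theta}$, and independently sample $\eta$ from $\mu$. Let $\sigma$ be given by Proposition 4.3.

A polygon of $\mathcal A$ extending $\xi$ visits every component of $\mathcal Z$, and each of its passages through $W$ stays in one such component. So $\mathcal N\cup\xi$ is connected, and $\sigma\in\mathcal B$. By (a) and (E2),

$$\mathsf H(\sigma)\ge\mathsf H(\xi)+h(\mu)|W^\circ|-C|\partial V|.$$

Since $\mathcal P(\mu)=0$, the middle term cancels $\mathbf E\sum_{W^\circ}u_x(\eta)$. Moreover $\mathbf Ev(\eta)\le C\varepsilon_0|\partial V|$.

Reflecting a window onto itself reverses its charge, so $q'$ has a symmetric law. Therefore $\mathbf E_\eta|q-q'|=\mathbf E_\eta\max(|q|,|q'|)$. By Lemma 4.1(ii) and (4.2),

$$2\,\mathbf E_\eta\sum|q-q'|\le\theta(\xi)+\iota|\partial W|.$$

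Now (E1) and (c) give $\log w(\mathcal B)\ge\log\sum_\xi e^{\psi-b\theta}-(C\varepsilon_0+\iota)b|\partial V|$. Lemma 4.4 concludes the proof. ∎

### 4.4. Step 4: the partition function without wall attraction

Let $\Lambda_N$ be an $N\times N$ square far above the wall, and let $\Xi_N$ be the total weight $w$ of the polygons it contains. Let $\mathcal A_N$ be the set of those that touch its left side and have more than $k^2$ sites.

For $\omega\in\mathcal A_N$, let $P_r(\omega)$ be the total perimeter of the components of $\Lambda_N\setminus A_\omega$ with perimeter at least $r$. For $r\ge R$, Proposition 4.5 applies to their union with $e_0=4N$. Summing over all possible unions gives

$$\sum_{\omega\in\mathcal A_N}w(\omega)e^{\tau P_r(\omega)}\le\Xi_{N+6\rho}\,\exp\big(8bN+N^2e^{-\tau r}\big).\tag{4.3}$$

**Lemma 4.6.** $\Xi_N\le e^{o(N^2)}$.

*Proof.* Suppose that $p=\limsup N^{-2}\log\Xi_N>0$. Along a subsequence realizing $p$, sample $\omega\in\mathcal A_N$ proportionally to $w$. Let $\nu$ be a limit of the spatial averages. It is carried by acyclic configurations, and $\mathcal P(\nu)\ge p$ by (E3).

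Conversely, every translation-invariant law $\nu'$ on acyclic configurations has $\mathcal P(\nu')\le p$. To see this, restrict a sample to $\Lambda_N$, close it into a polygon within a ring of tiles by Lemma 4.2(i), and use (E1) and (E2). Since $\mathcal P$ is affine and vanishes on the empty configuration, $\nu$ gives no mass to that configuration.

By (4.3) and Jensen's inequality, a given edge bounds a vacant component of perimeter at least $r\ge R$ with $\nu$-probability at most $e^{-\tau r}$. So all vacant components are finite. A component of perimeter $r$ has at most $r^2$ sites. Using (4.2) and $R\le Cb$, we get

$$\nu(0\text{ vacant})\le R\phi+2\sum_{r\ge R}re^{-\tau r}\le\iota .$$

Thus $\nu\in\mathcal D$, which contradicts (4.1). ∎

For a pattern $\xi$ on a rectangle $B$, define $w_B(\xi)$ like $w$, but counting only the edges of $\partial A_\xi$ with both endpoints in $B$.

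**Lemma 4.7.**

(i) The acyclic patterns on a rectangle $B$ have total weight $w_B$ at most $e^{Cb|\partial B|}$.

(ii) For all $n$ and $\ell$, $\;w(\{\omega\in\Omega_n^+:|\Gamma|=\ell\})\le\ell^4e^{Cb-\tau\ell}$.

*Proof.* (i) This is trivial if a side of $B$ is less than $r_0$. Otherwise, put arbitrary acyclic patterns in $M^2$ copies of $B$, separated and surrounded by corridors of tiles. Lemma 4.2(i) completes them into one polygon, at a cost $e^{-Cb|\partial B|}$ per copy. Let $M\to\infty$ and use Lemma 4.6.

(ii) The leftmost and rightmost columns of a polygon contain vertical edges. Sort the polygons by width, height, and the heights of the lowest such edge on each side. There are at most $\ell^4$ classes. Let $z$ be the weight of one of them.

Form $M$ rows of $M$ members of the class, reflecting every second one. Join neighbours through a $2\times2$ square placed between their marked edges. Separate the rows by three empty lines, and attach them all to a vertical ladder on the left. We obtain distinct polygons, of total weight at least $z^{M^2}e^{-CbM^2-O(M)}$.

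Enclose each in a rectangle with sides $O(M)$, whose left side is covered by the ladder and whose other sides are at distance $3$ from the rows. Let $V$ be the vacant component of the rectangle containing its upper right corner. Then $|\partial V|\ge M^2(\ell-C)$ and $e_0=O(M)$. Proposition 4.5, summed over $V$, and Lemma 4.6 give

$$z^{M^2}e^{-CbM^2}\le e^{-\tau M^2(\ell-C)+o(M^2)}.$$

Let $M\to\infty$. ∎

**Lemma 4.8.** For $m\ge0$ and $\delta\ge0$:

(a) $e^{-Cb\sqrt n}\le\tilde Z_n(0)\le e^{Cb-cb\sqrt n}$;

(b) $\tilde Z_{n+m}(\delta)\ge e^{-Cb\sqrt m}\tilde Z_n(\delta)$;

(c) $\tilde Z_{n+m}(0)\le n^Ce^{Cb\sqrt m}\tilde Z_n(0)$ for large $n$.

*Proof.* (a) The upper bound follows from Lemma 4.7(ii) and $|\Gamma|\ge4\sqrt n$. For the lower bound we may assume $n\ge C$.

Let $\xi$ be a sample of $\mu$ on a square $B$ of side $\lceil2\sqrt n\rceil$, and let $X=\log(w_B(\xi)/\mu(\xi))$. Then $\mathbf EX\ge0$ by (E2), and $\mathbf Ee^X\le e^{Cb\sqrt n}$ by Lemma 4.7(i). Hence $X\ge-Cb\sqrt n$ with probability at least $3/4$. Also $|A_\xi|\ge n$ with probability at least $3/4$. So the acyclic patterns with at least $n$ occupied sites have total weight at least $e^{-Cb\sqrt n}$.

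Delete columns from the right, stopping when the remaining sites and a surrounding ring of tiles number at most $n$. By Lemma 4.7(i), summing over the deleted part costs $e^{Cb\sqrt n}$. Close the pattern by Lemma 4.2(i). At most $C\sqrt n$ sites are now missing, and we add them by repeatedly pushing a top edge upwards.

(b) For $m=2$, push a top edge upwards. For $m\ge4$, place a polygon of length $m$ just above the given one, so that a top edge faces a bottom edge. Replace these two edges by the other two sides of their unit square; we call this a *flip*. With a fixed rule for choosing the edges, the map is injective and the weight is at least the product of the weights. Now use (a).

(c) If $m>cn$, this follows from (a). Otherwise, by (a) and Lemma 4.7(ii), half of $\tilde Z_{n+m}(0)$ comes from polygons of diameter at most $C\sqrt n$. Such a polygon has at least $ct^2$ sites in some square of side $t=C(\sqrt m+1)$.

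Erase this square, and close the rest of the polygon within a ring of tiles along the inside of its boundary. For a large enough constant in $t$, the new length lies in $[n-t^2,n]$. Lemma 4.7(i) bounds the sum over the erased pattern, and (b) brings the length back to $n$. ∎

### 4.5. Step 5: weak attraction

Let $\omega\in\Omega^+_n$ have $j$ contacts. Each contact has an edge of $\omega$ along the wall, so $\omega$ has at least $j/3$ disjoint such edges. Push any subset of them down by one unit. Each push multiplies $w$ by at least $x=e^{-\beta-2\lambda}$.

For given $n$, the resulting polygon determines $\omega$ and the subset. By Lemma 4.8(c),

$$w(\{Q=j\})\,(1+x)^{j/3}\le\sum_{i\le j}\tilde Z_{n+2i}(0)\le n^Ce^{Cb\sqrt j}\,\tilde Z_n(0).$$

Let $\delta_0=\frac16\log(1+x)\ge ce^{-\beta}$. For $\delta\le\delta_0$ we obtain

$$w_\delta(\{Q=j\})\le n^Ce^{Cb\sqrt j-\delta_0j}\,\tilde Z_n(0).\tag{4.4}$$

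Summing over $j$ proves Theorem 3.1(i).

### 4.6. Step 6: a film that attracts the dense phase

From now on $\delta=\delta_c-\varepsilon b$. By Section 5, $0<\delta\le3b$.

Since $\delta_c+1>\delta_c$, there is a length $n_*$ with $\tilde Z_{n_*}(\delta_c+1)\ge n_*^3$. So some class of polygons of that length, with a common width and common heights of the left and right marked edges, has $w_{\delta_c+1}$-weight at least $1$. Chain such polygons as in Section 5. For arbitrarily large $\ell$, we get a family of polygons in $[0,\ell)\times[0,n_*)$ that touch both vertical sides and have $w_\delta$-weight at least $e^{-(\varepsilon b+1)\ell}$.

Let $V$ be the vacant component of $[0,\ell)\times[0,n_*+3L)$ containing the top row. It does not meet the wall. By the count of dual cycles, some value of $V$ retains a fraction $C^{-\Pi}$ of the weight, where $\Pi=|\partial V|\ge2\ell$. Apply Lemma 4.4 to this subfamily, with $e_0=\ell+O(1)$, and call the resulting set $W_0$. In this step, $O(1)$ is uniform in $\ell$.

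Let $G$ be the union of the cells outside $W_0$ that are contained in $[L,\ell-L)\times[0,n_*+3L)$. Let $\mathcal F$ be the set of restrictions to $G$ of our polygons.

Let $S\supset V^{[3\rho]}$ be a rectangle of cells resting on the wall, of width $\ell'=\ell+O(1)$ and height $O(1)$. We call its translates by multiples of $(\ell',0)$ *slots*. Let $W$ be $\mathbb H$ minus the copies of $G$ in all slots. Define $\psi_S$ and $\theta_S$ like $\psi$ and $\theta$ for this $W$, but counting one slot only.

The upper boundary of $W_0$ contributes at least $\ell$ edges to $\partial(A_\xi\cup W_0)$ and at least $(1-\alpha)\ell$ to $\theta$. It is absent from $\psi_S$ and $\theta_S$. All other differences occur in regions of size $O(1)$ at the two ends. Hence

$$\log\sum_{\xi\in\mathcal F}e^{\psi_S-b\theta_S}\ge\tfrac78\alpha b\Pi-2b\ell+(2-\alpha)b\ell-(\varepsilon b+1)\ell-C\Pi-O(1)\ge\tfrac14\alpha b\Pi\tag{4.5}$$

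for large $\ell$, since $\ell\le\Pi/2$. We fix such an $\ell$.

In each slot, let $\mathcal Z$ be the set of Step 3 together with the cells of $S$ that are not contained in the vertical band $[L,\ell-L)$. This set is connected, contains the collar, and touches its copies in the neighbouring slots. Per slot, $|\mathcal N|$ and $|\partial W|$ are at most $C\Pi$.

### 4.7. Step 7: cutting a globule and laying it on the film

We first describe how to *join* a configuration of $J$ cycles in $\mathbb H$, of size and diameter $O(n)$. As long as two cycles are adjacent, merge them by Lemma 4.2(ii). The weight is then the product of the weights of the cycles. Lower these onto the wall, slide one towards another until they are adjacent, merge them, and repeat.

The result is one polygon touching the wall. The length changes by $O(J)$, $\log w_\delta$ decreases by at most $O(J)$, and there are $n^{O(J)}$ preimages.

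Given a polygon, call a site *defective* if it lies in a bounded vacant component or within distance $2K$ of a bad block.

**Proposition 4.9.** There is a constant $C_*$, depending only on $\varepsilon$, with the following property. Let $\mathcal G$ be a family of polygons of length $m=O(n)$ with $|\Gamma|=O(\sqrt n)$, whose bounding boxes have the same lower left corner. Let $I$ be an interval of rows, and let $a$ be of order $n$. Assume that each polygon has

- sites both above and below $I$,
- at least $a$ sites in $I$,
- at most $a/C_*$ defective sites.

Then, for some $c'>0$ and all large $n$, there are $n_1,n_2$ such that $n_1+n_2=m+O(\sqrt n)$ and

$$\tilde Z_{n_1}(\delta)\,\tilde Z_{n_2}(\delta)\ge e^{c'\sqrt n}\,w(\mathcal G).$$

Up to $O(\sqrt n)$, $n_1$ is the number of sites of some polygon of $\mathcal G$ above some row of $I$.

*Proof.* Note that $|I|$ is of order $\sqrt n$. Sample $\eta\in\mathcal G$ proportionally to $w$. With the lexicographic order, set

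$$g_x=\mathsf H(\eta_x\mid\eta_y,\ y<x)-\mathbf Eu_x(\eta),\qquad\text{so that}\qquad\sum_xg_x=\log w(\mathcal G).$$

*The construction.* Fix $t\in[0,\ell')\times I$. We treat $\eta-t$ and its mirror image in the line $y=-\frac12$ in the same way, obtaining two polygons $\omega_1,\omega_2$.

Call a slot *outer* if its $L$-neighbourhood in the plane lies in the unbounded vacant component. Call it *inner* if this neighbourhood avoids that component, and *borderline* otherwise. Leave the outer slots empty. In each other slot, put on $G$ an independent pattern $\xi$ with law proportional to $e^{\psi_S-b\theta_S}$, and sew it to the globule by Proposition 4.3.

The parity condition holds for each maximal run of non-outer slots. Indeed, the edges of $\xi$ enter the collar across closed curves. Those of the globule enter across closed curves, or across a curve with both ends in the unbounded vacant component.

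Each run yields at most one cycle and contains a borderline slot. Finally, join the cycles. Let $J$ be the total number of borderline slots in the two halves.

*The estimate for fixed $t$.* Let $D_t$ be the complement of the union of $W^\circ$ and its mirror image, translated by $t$. By the chain rule,

$$\mathsf H(\eta_{D_t^c})\ge\sum_{x\notin D_t}\mathsf H(\eta_x\mid\eta_y,\ y<x).$$

The pair $(\omega_1,\omega_2)$ determines the runs, $\eta_{D_t^c}$ and the patterns $\xi$ up to $n^{O(J)}$ choices, times $e^{C\Pi}$ per non-outer slot. Proposition 4.3(c) and (4.5) therefore bound $\mathsf H(\omega_1,\omega_2)+\mathbf E\log\big(w_\delta(\omega_1)w_\delta(\omega_2)\big)$ from below by

$$\sum_{x\notin D_t}g_x+b\,\mathbf E\sum_{\text{inner slots}}\Big[\big(\tfrac\alpha4-\iota\big)\Pi+\theta_S(\xi)-2\sum|q-q'|-Cv(\eta)\Big]-O(\log n)\,\mathbf EJ.\tag{4.6}$$

We now average the three terms over $t$. A pair consisting of $t$ and a slot corresponds to a position $z\in\mathbb Z\times I$ of the slot relative to $\eta$.

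*The last term.* A borderline position is within distance $O(1)$ of $\Gamma$, so there are $O(\sqrt n)$ of them. The average of $J$ is thus $O(1)$.

*The first term.* The probability that $x\in D_t$ is $O(n^{-1/2})$. Except on $O(1)$ rows, it is constant on the rows of $I$ and zero elsewhere. We have $|g_x|=O(1)$. By Lemma 4.7(i) and (E1), the sum of $g_x$ over the rows of $I$ is at most $O(\sqrt n)$. So the first term averages to at least $\log w(\mathcal G)-O(1)$.

*The middle term.* All slots use the same law of $\xi$, so we may fix $\eta$ and $\xi$. For each half there are at least $a-O(\sqrt n)$ inner positions. Each of the at most $C\Pi$ sites examined by $v(\eta)$ is vacant for at most $a/C_*$ of them. Likewise, by Lemma 4.1(ii), each window of $\eta$ fails to be calm for at most $a/C_*$ of them.

Fix a pair of facing windows. Shifting $z$ by one unit along the windows turns $q'$ into $-q'$, up to an error of at most $2$. For such a pair of positions, the two values of $|q-q'|$ add up to at most $2\max(|q|,|q'|)+2$. All but $O(\sqrt n)$ inner positions can be paired in this way.

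Summing over the windows, we find that the bracket in (4.6), summed over the inner positions, is at least

$$\Pi\big(\tfrac\alpha8a-Ca/C_*\big)-O(\sqrt n).$$

Choose $C_*=16C/\alpha$ and divide by $\ell'|I|$. The average of the middle term is then at least a positive multiple of $\sqrt n$.

We conclude by choosing a good $t$, applying (E1), and selecting the best pair of lengths. The statements on the lengths hold because all changes involve $O(\sqrt n)$ sites. ∎

### 4.8. Step 8: proof of Theorem 3.1(ii)

Let $d_m=\log\sup_{m'\ge m}\tilde Z_{m'}(0)-\log\tilde Z_m(0)$.

**Lemma 4.10.** For large $m$, at least half of $\tilde Z_m(0)$ comes from polygons with $|\Gamma|\le C\sqrt m$ and at most $\iota m+C(d_m/b)^2$ defective sites.

*Proof.* All the bounds below hold outside a set of relative weight $o(1)$. We use throughout that $\tilde Z_m(0)\ge e^{-Cb\sqrt m}$.

The bound on $|\Gamma|$ follows from Lemma 4.7(ii). Place the polygon in the corner of $\Lambda_N$, with $N=C\sqrt m$. Multiplying Lemma 4.1(i) over the blocks and using Markov's inequality gives

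$$b|\partial A|+k^2\,\#\{\text{frozen blocks}\}\le\iota m.$$

So at most $\iota m$ sites are near a bad block. At most $R|\partial A|\le\iota m$ sites lie in vacant components of perimeter less than $R$.

By Lemma 4.8(a), $\Xi_N$ grows at most polynomially. Hence (4.3) gives $P_r\le N^2e^{-\tau r}+O(\sqrt m)$ for all $R\le r\le m^{1/8}$ simultaneously. The components with perimeter in this range have at most $\sum_rrP_r\le\iota m$ sites.

Let $P$ be the total perimeter of the remaining bounded components. For given $P$, their union takes at most $e^{CP}$ values. Apply Proposition 4.5 with $e_0=0$. The polygons of $\mathcal B$ have length at least $m-C\rho P$. By Lemma 4.8(b), a given value $P>0$ therefore has relative weight at most

$$m^C\exp\big(CP-3\tau P+Cb\sqrt{\rho P}+d_m\big)\le m^Ce^{d_m-\tau P}.$$

So $P\le(d_m+C\log m)/\tau$, and these components have at most $P^2$ sites. ∎

Let $n_0$ be an even integer with $n-n_0\sim n^{2/3}$. By Lemma 4.8(c), $\tilde Z_{n_0}(0)\ge e^{-o(\sqrt n)}\tilde Z_n(0)$. It thus suffices to compare $\tilde Z_n(\delta)$ with $\tilde Z_{n_0}(0)$. Let $\gamma$ be small, and then $\gamma'$ much smaller. Both depend only on $\varepsilon$.

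*Case $d_{n_0}\le\gamma b\sqrt n$.* Take the polygons of length $n_0$ given by Lemma 4.10, and fix their height, at a polynomial cost. Let $I$ consist of all their rows except the first and the last. They have at most $(\iota+C\gamma^2)n$ defective sites, so Proposition 4.9 applies with $a=n/2$.

Join the two resulting polygons. The length is $n_0+O(\sqrt n)\le n$. Lemma 4.8(b) then gives
$$\tilde Z_n(\delta)\ge e^{c'\sqrt n-o(\sqrt n)}\tilde Z_{n_0}(0).$$

*Case $d_{n_0}>\gamma b\sqrt n$.* Let $m>n_0$ realize the supremum in $d_{n_0}$. Then $d_m=0$, and $m\le Cn$ by Lemma 4.8(a). Take the polygons of length $m$ given by Lemma 4.10.

Count their sites from the top. Let $I$ be the set of rows where this count passes from $(1-2\gamma')n$ to $(1-\gamma')n$, and fix $I$ at a polynomial cost. Proposition 4.9 applies with $a=\gamma'n/2$, and gives $(1-3\gamma')n\le n_1\le n$.

Since $\delta\le\delta_c$, (5.1) below gives $\tilde Z_{n_2}(\delta)\le n_2^2$. By Lemma 4.8(b),

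$$\tilde Z_n(\delta)\ge n^{-C}e^{-Cb\sqrt{\gamma'n}}\,\tilde Z_m(0)\ge e^{\gamma b\sqrt n/2}\,\tilde Z_{n_0}(0).$$

This proves (ii) at $\delta=\delta_c-\varepsilon\beta/2$, and hence for all larger $\delta$. ∎

### 4.9. Proof of Corollary 3.2

The function $\Phi(\beta,\cdot)$ is finite, convex and non-decreasing on $[0,\delta_c)$. It equals $\Phi(\beta,0)$ below $\underline\delta_s$ and exceeds it above $\overline\delta_s$. This gives (i).

For $\delta<\delta+t<\underline\delta_s$ and $y>0$, we have
$$\mathbf P_n^{\beta,\delta}(Q\ge y\sqrt n)\le e^{(\Delta_n(\delta+t)-ty)\sqrt n}\to0.$$
Together with (4.4), this gives (ii).

Finally,
$$\mathbf P_n^{\beta,\delta}(Q\le c'\sqrt n)\le e^{(\delta c'-\Delta_n(\delta))\sqrt n}.$$
If $\delta>\overline\delta_s$, this tends to $0$ for small $c'$. The upper bound in (iii) follows from $Q\le|\Gamma|$ and Theorem 2.1(i). ∎

## 5. Proof of Theorem 2.1

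Sort $\Omega_n^+$ into at most $n^2$ classes, according to the heights of the lowest vertical edges in the leftmost and rightmost columns. To *chain* $j$ polygons of one class, place them side by side, reflect every second one, and flip the facing marked edges. This is injective, and the weight is at least the product of the weights. So

$$\tilde Z_{jn}(\delta)\ge\big(n^{-2}\tilde Z_n(\delta)\big)^j.$$

With Lemma 4.8(b), it follows that $F(\delta)=\lim\frac1n\log\tilde Z_n(\delta)$ exists and that

$$\tilde Z_n(\delta)\le n^2e^{nF(\delta)}.\tag{5.1}$$

Thus $f=\beta+\lambda+F$. The function $F$ is convex, continuous and non-decreasing, and $F(0)=0$ by Lemma 4.8(a).

Let $\delta_c=\max\{\delta:F(\delta)=0\}$. Since $Q\le|\Gamma|$, Lemma 4.7(ii) gives $\delta_c\ge\tau$. The rectangle with two rows gives $\delta_c\le2b+2\lambda\le\beta+8$.

For $\delta<\delta_c$, Hölder's inequality, (5.1) at $\delta_c$, and Lemma 4.7(ii) yield

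$$w_\delta(\{|\Gamma|=\ell\})\le n^2\big(\ell^4e^{Cb-\tau\ell}\big)^{1-\delta/\delta_c}.$$

Since $|\Gamma|\ge4\sqrt n$ and $\tilde Z_n(\delta)\ge e^{-Cb\sqrt n}$, this proves (i).

For $\delta>\delta_c$, the polygons with $Q\le c'n$ have weight at most $e^{\delta c'n}\tilde Z_n(0)$. This is negligible if $\delta c'<F(\delta)$, which proves (ii). ∎

## 6. Proofs of technical results

### 6.1. Proof of Lemma 4.2

**Lemma 6.1.** There is $r_0$ with the following property. Let $B$ be a rectangle whose sides lie in $[r,2r]$, with $r\ge r_0$, and let an even number of edges enter $B$. Set aside the corners entered twice, together with their edges. Pair the other entering edges arbitrarily. Then these can be connected by disjoint paths in $B$, avoiding the corners set aside, that form a single cycle with the pairing.

*Proof.* We grow the paths inwards, one ring of sites at a time. Each growing tip has a *partner*, which is the other end of its arc. Until the last step we connect only tips that are not partners, so no cycle closes.

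At the start of a round, the tips are at distinct sites of the outer ring of the current rectangle. No other site of that rectangle is used, except possibly corners. For a corner $x$, let $x',x''$ be its neighbours on the ring, and let $x^*$ be their other common neighbour. A round consists of four operations.

1. A tip at $x$ moves to $x'$ or $x''$ if one of them has no tip. Otherwise it is connected to one of these two tips that is not its partner.
2. Suppose that $x'$ and $x''$ now both carry tips. If they are not partners, connect them through $x^*$. If they are, move one of them a step away from $x$ along the ring. Connect it to the tip there, if any, which cannot be its partner.
3. On each side, at distance at least $3$ from the corners, group the tips into consecutive triples. Connect the middle tip of each triple, along the ring, to a neighbour that is not its partner.
4. All remaining tips step inwards. They reach distinct sites.

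A round turns $j$ tips into at most $j/3+28$. After $C\log r$ rounds, at most $50$ remain.

We now drop operation 3. Instead, just after operation 1, we slide one tip towards the midpoint of its side, as far as it can go. We choose the tip closest to a midpoint among those that have not yet been slid. In operation 2 we use a side on which no slide occurred.

After at most $51$ further rounds, all tips are far from the corners and no corner is used. In each later round, connect two cyclically consecutive tips that are not partners, and move the others inwards. When two tips remain, connect them. ∎

*Proof of Lemma 4.2(i).* Put one or two edges across the middle of each side shared by two tiles of $\mathcal T$. Using a spanning tree of each component, we can arrange that every tile is entered an even number of times. Fill the tiles by Lemma 6.1 with arbitrary pairings. If a tile has no paired edge, put a unit square in it.

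Then refill each tile once, using the pairing given by the arcs outside it. A refill merges the cycles through the tile and splits none. Since neighbouring tiles share an edge, the claim follows.

*Proof of Lemma 4.2(ii).* Consider the graph whose nodes are the cycles meeting $\mathcal N$ and the vacant sites of $\mathcal N$, and whose edges are the lattice edges of $\mathcal N$. Take a spanning forest and discard the trees that contain no cycle. At most $v+j$ edges remain.

Use tiles aligned with the wall. Let $\mathcal T$ be the union of the tiles of $\mathbb H$ within distance $1$ of the remaining edges. Erase $\sigma$ in $\mathcal T$ and apply (i).

The surviving arcs of an old cycle lie on one new cycle. An old cycle through an endpoint of a forest edge is absorbed into the cycle of the corresponding component of $\mathcal T$. Every component of $\mathcal T$ contains such an endpoint. So each tree yields at most one cycle. ∎

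### 6.2. Proof of Proposition 4.3

**Lemma 6.2.** There is $T=T(K)$ with the following property. Consider a rectangle with $T$ columns and $JK$ rows. Let edges enter it through its left and right sides, with window charges $q_i$ and $q_i'$ for $i\le J$. Let at most one further edge enter at each end of its last column. If the total number of entering edges is even, the rectangle can be filled so that:

(i) it has at most $\frac12\sum_i|q_i-q_i'|+CJ$ vacant sites, of which at most $CJ$ are in the last column;

(ii) for any completion into a finite configuration, flips inside the rectangle reduce the number of cycles meeting it to at most $CJ$, all of which meet the last column.

*Proof.* Between two consecutive columns, call a row a *gap* if its horizontal edge is absent, and give it the sign of that edge. The signs of the gaps in a window add up to $-q$.

We fill a column by choosing disjoint vertical edges, called *dominoes*. Each row of a domino switches between gap and non-gap. The other rows keep their status, and a gap that is kept produces a vacant site. A gap carried by a domino to the adjacent row keeps its sign.

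*One window.* Consider $K$ rows and $T-1$ columns, with charges $q\equiv q'\pmod2$ on the two sides. In the first column, use those dominoes $(2i-1,2i)$ that contain a gap.

The rows now split into *lines* and *waves*. A line is a single row with no gap. A wave is a pair of rows with one gap, and it has the sign of that gap. Repeating the domino of each wave sustains this state with no vacant site. While the rest is sustained, each of the following moves takes at most two columns.

- A wave and an adjacent line are exchanged. Wait until the gap is next to the line, and use the domino covering these two rows.
- Two adjacent waves of opposite signs become four lines. Their gaps are adjacent at every second column, and one domino removes both.
- A wave changes sign. Omit its domino once, which leaves one vacant site.

The first two moves reduce the state to $|q|$ waves of equal sign. With all three, each vacant site changes the charge by $2$, either towards zero or from $\pm1$ to $\mp1$.

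Do the same from the right side, working leftwards. Both sides can reach a common charge, with $|q-q'|/2$ vacant sites in total. Using at most two more, we ensure that a line is present. Move all waves to the bottom. The two states then coincide, because the position of the gap in a wave is determined by its sign and its column. The number of columns needed is bounded in terms of $K$.

No domino used in either half connects two paths coming from the outer side of that half. So every path in the window crosses the middle columns. In those columns, move one line down through all the waves and back, pausing at each position. Any two consecutive paths then occupy opposite sides of some unit square, and these squares can be chosen disjoint.

Given a completion, go through these squares and flip each one whose two edges lie on different cycles. This puts the whole window on one cycle, without changing the occupied set.

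*The last column.* Here we fix the parities. Consider the dominoes $(2i,2i+1)$. Use one that lies inside a window if and only if it contains a gap on the right side. Use those that straddle two windows or not, in such a way that each window has charges of equal parity on its two sides. This can be done from bottom to top, because the total number of entering edges is even.

Each charge changes by at most $4$. Only the first and last rows of a window can be vacant in this column, or disconnected from the rest of the window. The lemma follows. ∎

*Proof of Proposition 4.3.* A component of the collar is bounded by closed curves. Each is crossed either only by $\xi$ or only by $\eta$, and an even number of times.

Orient each strip so that its last column runs along $\partial W$. Put zero or one edge between adjacent pieces, using the ends of the last columns for the strips. By a spanning tree argument, every piece can be made to be entered an even number of times. Fill the joints by Lemma 6.1 and the strips by Lemma 6.2, and perform the flips.

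There are at most $C|\partial W|/L$ joints and at most $|\partial W|/K$ pairs of windows. So the collar has at most $\frac12\sum|q-q'|+\iota|\partial W|$ vacant sites. At most $\iota|\partial W|$ of them lie in $\mathcal N$, which contains the sites of the collar on the wall.

Every cycle meets the collar, and hence meets $\mathcal N$. There are at most $\iota|\partial W|$ cycles. Lemma 4.2(ii) now gives (a) and (b), and lowers $\log w_\delta$ by at most $Cb\,v(\eta)+\iota b|\partial W|$.

Before this last operation, each edge between an occupied and a vacant site is of one of four kinds:

- an edge of $\partial(A_\xi\cup W)$;
- an edge of $\partial A_\eta$ inside $W^\circ$;
- an edge at a site counted by $v(\eta)$;
- one of the four edges at a vacant site of the collar.

The last kind costs at most $2b\sum|q-q'|+\iota b|\partial W|$. The occupied sites of the collar cost at most $C\lambda T|\partial W|\le\iota b|\partial W|$. The missing wall contacts cost at most $\iota b|\partial W|$. This proves (c). ∎

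### 6.3. Proof of Lemma 4.1

(i) In a full pattern, the horizontal edges are determined by one row and by the set of agreeing horizontal pairs. The vertical edges of a column are then determined by one of them. So the number of frozen patterns is at most

$$2^{2k+2}\sum_{i\le\alpha_0k^2}\binom{k^2}{i}\le e^{sk^2/2},$$

if $\alpha_0$ is small and $k$ is large. Since $\lambda\ge s$, the sum in (i) is at most

$$1+F_ke^{-sk^2}+e^{-sk^2/4}+7^{k^2}e^{-4k^2}\le e^{o(k^2)}.$$

(ii) The blocks within distance $K$ of the window are either all empty, in which case $q=0$, or all full and not frozen. In the second case, the window runs along at least $\kappa-1$ whole blocks. So some parallel window within distance $k$, on the same rows, contains $j\ge\alpha_0K/3$ agreeing pairs.

At least $j/2$ of these pairs are disjoint, and each contributes zero to the charge. That window therefore has charge at most $K/2-j/2$ in absolute value.

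Summing the degrees with alternating signs along a full column shows that consecutive parallel windows have charges differing by at most $2$. Hence $|q|\le K/2-\alpha_0K/6+2k$. Take $\kappa\ge24/\alpha_0$ and $\alpha=\alpha_0/6$. ∎

### 6.4. Proof of Lemma 4.4

*Rounding a set to cells.* Let $Y$ be a finite set with $j$ components, and let $Y'=Y\cup(Y+(1,0))$. Then $Y'$ has no more maximal horizontal segments than $Y$.

Let $E_h$ and $E_v$ count the horizontal and vertical edges inside $Y$, and let $U$ count its unit squares. The number of maximal vertical segments of $Y'$ is at most $(2|Y|-E_h)-(2E_v-U)$. This exceeds the number for $Y$ by the Euler characteristic $|Y|-E_h-E_v+U$, which is at most $j$. Iterating in both directions, we see that thickening $Y$ by $t$ increases its perimeter by at most $8tj$.

Let $W(Y)$ be the union of the cells meeting $Y^{[1]}$, for a grid with uniformly random offset. Ignore the wall for the moment. A square of the grid is selected exactly when its corner lies in a fixed thickening of $Y$, by at most $L+1$ in each direction. Each boundary edge of that thickening lies on a line through the corners with probability $1/L$. It then accounts for at most one side of length $L$. Intersecting with $\mathbb H$ does not increase perimeters, so

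$$\mathbf E|\partial W(Y)|\le|\partial Y|+CLj,\tag{6.1}$$

with an absolute constant $C$. The grid has a cell of height less than $10T$ with probability at most $10T/L\le\iota$.

We only use sets $Y\supset V$ all of whose components meet $V$. For these, $j\le|\partial V|/R$.

*Choosing $W$ for one polygon.* Fix $\omega\in\mathcal A$ and write $A=A_\omega$. Put $\Delta=|\partial A|-|\partial(A\cup W)|$, and let $\chi(W)$ be the sum of $\chi$ over the blocks contained in $W$. We claim that some $W$ with the geometric properties of the lemma satisfies

$$b\Delta+\chi(W)-b\theta\ge\tfrac{15}{16}\alpha b|\partial V|-2be_0.\tag{6.2}$$

Let $N_\partial$ be the number of edges of $\partial A$ inside $W$. Then $N_\partial\le\Delta+|\partial W|$, and $W$ contains at most $N_\partial$ mixed blocks. Let $N_{\rm bad}$ be the number of bad blocks that are contained in $V^{[\rho]}$ and do not meet the wall.

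*First case: $k^2N_{\rm bad}>\varepsilon L|\partial V|$.* Take $W=W(V^{[\rho]})$. By (6.1), we can choose the grid so that $|\partial W|\le2|\partial V|$. Each of the bad blocks is frozen or contributes to $N_\partial$. Since $\theta\le2|\partial W|$, the left side of (6.2) is at least

$$\tfrac s4k^2N_{\rm bad}-3b|\partial W|\ge\big(\tfrac s4\varepsilon L-6b\big)|\partial V|\ge b|\partial V|.$$

*Second case: $k^2N_{\rm bad}\le\varepsilon L|\partial V|$.* Let

$$m_i=\min\{|\partial Y|:V\subset Y\subset V^{[3iL]}\}.$$

This sequence is non-increasing and $m_0=|\partial V|$. So $m_i-m_{i+1}\le\varepsilon|\partial V|$ for some $i<\lceil1/\varepsilon\rceil$. Let $Y$ be a minimizer for $m_i$, and let $W=W(Y)\subset V^{[3(i+1)L]}$.

The quantity $|\partial W|-m_{i+1}$ is non-negative, and by (6.1) its mean is at most $2\varepsilon|\partial V|$.

Windows along the wall have zero charge. Any other window that is not calm lies within distance $K$ of one of the $N_{\rm bad}$ blocks. Such a block is this close to a grid line with probability at most $CK/L$, and it then affects at most $C$ windows.

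By Markov's inequality, some grid therefore satisfies

$$|\partial W|\le m_{i+1}+6\varepsilon|\partial V|,\qquad\theta\le(1-\alpha+C_0\varepsilon)|\partial V|,$$

where $C_0$ is absolute.

Let $X=A\cup V$, so that $|\partial X|\le|\partial A|-|\partial V|+2e_0$. We have $V\subset X\cap W\subset V^{[3(i+1)L]}$, and hence $|\partial(X\cap W)|\ge m_{i+1}$. By submodularity of the perimeter,

$$|\partial(A\cup W)|=|\partial(X\cup W)|\le|\partial X|+|\partial W|-|\partial(X\cap W)|\le|\partial X|+6\varepsilon|\partial V|.$$

So $\Delta\ge(1-6\varepsilon)|\partial V|-2e_0$. Also $\chi(W)\ge-4k^2(\Delta+|\partial W|)$. This gives (6.2) once $\varepsilon$ is small compared with $\alpha/C_0$.

*Summation.* There are at most $e^{|\partial V|}$ choices of the grid and of $W$, since only cells near $\partial V$ are undetermined. Keep the choice whose polygons have the largest total weight.

Let $\omega$ be one of these polygons, with restriction $\xi$ to $W^c$. Using $Q(A)\le Q(A\cup W)$ and (6.2),

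$$w_\delta(\omega)\le e^{\psi(\xi)-b\theta(\xi)}\;e^{-\frac{15}{16}\alpha b|\partial V|+2be_0}\;e^{-\lambda|A\cap W|+\chi(W)}.$$

It remains to sum the last factor over the patterns on $W\setminus V$, a set of at most $C\rho|\partial V|$ sites. Apply Lemma 4.1(i) to the blocks contained in $W$ that meet this set. Bound the at most $Ck|\partial W|$ other sites by seven states each. The sum is at most

$$\exp\big(C\epsilon_k\rho|\partial V|+Ck|\partial V|\big)\le e^{\iota b|\partial V|}.$$

Summing over $\xi$ proves the lemma. ∎
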